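\documentclass{article}

\usepackage[utf8]{inputenc}
\usepackage{a4wide}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{problem}{Problem}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\newenvironment{proof}{\medskip\noindent\textbf{Proof.}}{\hfill$\square$\par\medskip}

\title{Work-efficient parallel depth-first search\\ via balanced path separators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In a connected undirected graph with $n$ vertices and $m$ edges, a rooted spanning tree is a \emph{depth-first search (DFS) tree} if every edge of the graph joins a vertex to one of its ancestors. Such a tree is found sequentially in linear time, but the known parallel algorithms either perform far more than linear work or have depth about $\sqrt n$. We show that a DFS tree with a prescribed root can be computed deterministically with $m\log^{O(1)}n$ work and $\log^{O(1)}n$ depth. Both bounds are optimal up to polylogarithmic factors. The main step is the construction of a balanced separator spanned by polylogarithmically many paths. We sweep a separator until one of its sides is large and connected, and then merge its paths along low-degree trees of that side. No maximum matching is ever computed.
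\end{abstract}

\section{Introduction}

The parallel complexity of depth-first search has been studied for more than forty years. Given a connected undirected graph $G$ with $n$ vertices and $m$ edges, and a vertex $r$, the task is to output any DFS tree of $G$ rooted at $r$. A parallel algorithm is measured by its \emph{work}, the total number of operations, and by its \emph{depth}, the number of parallel steps. Aggarwal and Anderson~\cite{AA} gave a randomized algorithm of polylogarithmic depth. It relies on minimum-weight perfect matching, and its work is a large polynomial. At the other extreme, Ghaffari, Grunau and Qu~\cite{GGQ} achieved work $\tilde O(m)$ with depth $\tilde O(\sqrt n)$, where $\tilde O$ hides polylogarithmic factors. To our knowledge, it has remained open whether near-linear work and polylogarithmic depth can be achieved together, even with randomization.

We show that they can, and with a deterministic algorithm.

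\paragraph*{Related work}
Reif~\cite{Reif} proved that computing the lexicographically first DFS order is P-complete, so the freedom to choose the tree matters. Planar graphs were handled by Smith~\cite{Smith}, and with a linear number of processors by Hagerup~\cite{Hag}. For general graphs, Goldberg, Plotkin and Vaidya~\cite{GPV} gave a deterministic algorithm with depth $\tilde O(\sqrt n)$ and work $\tilde O(m\sqrt n)$. The method of~\cite{AA} was extended to digraphs in~\cite{AAK}.

Through~\cite{AA}, the derandomization of DFS is tied to that of bipartite matching. The latter problem is in quasi-NC~\cite{FGT}, and an NC algorithm was recently announced~\cite{CGGRT}. These algorithms are algebraic and their work is far from linear. Approximate flows with vertex capacities, a natural substitute for matchings, can be computed in undirected graphs with work $m^{1+o(1)}$ and depth $n^{o(1)}$~\cite{HJLSW}. These bounds are also too large for our purpose.

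\paragraph*{Main results}
Our main result, Theorem~\ref{th:main}, is that a DFS tree can be computed deterministically with work $m\log^{O(1)}n$ and depth $\log^{O(1)}n$. The same bounds follow for the maximal path problem of Anderson~\cite{And}, and for finding a path whose removal leaves components of size at most $n/2$. Apart from textbook primitives, the only result we use without proof is Cohen's algorithm for approximate flows in shallow acyclic networks~\cite{Coh}. The exponents of the logarithms are large, and we have not tried to reduce them.

\paragraph*{Main techniques: sweeping separators and low-degree hierarchies}
Our sweep resembles the approach used by Bessy, Thomass\'e and Viennot~\cite{BTV} to find large bi-trees in strongly connected digraphs. They sweep a DFS tree until the swept subtree has between $n/3$ and $2n/3$ vertices. This gives a partition $(I,C,O)$ in which $C$ separates $I$ from $O$ and is spanned by a circuit, or by a path in the undirected case. They then work with trees hanging from $C$. Circuit separators go back to Kao~\cite{Kao}.

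We use a similar partition in an iteration which needs no DFS tree. As in~\cite{AA}, the set $C$ is spanned by $k$ paths and the goal is to decrease $k$. We sweep these paths until a connected side $I$ holds half of the vertices. Every path can then be shortened until its first vertex has a neighbor in $I$. If $G$ has bounded degree, a spanning tree of $I$ links a constant fraction of these first vertices in pairs, by disjoint paths, and $k$ drops by a constant factor.

Large degrees are the real difficulty. All the first vertices may have the same unique neighbor in $I$, all the second vertices another one, and so on. We deal with this in three steps. Section~\ref{sec:hierarchy} computes in parallel a version of the low-degree hierarchy of Duan and Pettie~\cite{DP}, by a merging process in the spirit of F\"urer and Raghavachari~\cite{FR}. Section~\ref{sec:anchors} uses the hierarchy to connect prefixes of the paths to a few low-degree trees, or else to cut them off by a small set of vertices. In Section~\ref{sec:merging} we show that most of the cut vertices which are really needed can each merge two paths. This is an approximate form of the crown and expansion arguments of kernelization~\cite{CFJ,Tho}.

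\section{Definitions}

Throughout, $G=(V,E)$ is a connected simple undirected graph with $n\ge2$ vertices and $m$ edges, and $\lambda=\lfloor\log_2n\rfloor+1$. A path may consist of a single vertex. An algorithm is \emph{efficient} if it is deterministic and runs on a PRAM with work $m\log^{O(1)}n$ and depth $\log^{O(1)}n$. The variant of PRAM does not matter here. Sorting, prefix sums, connected components, spanning forests and the usual operations on rooted forests are efficient (see~\cite{JaJa}). In particular, given disjoint connected subgraphs, we can efficiently find a path with prescribed ends in each of them.

A \emph{network} is an acyclic digraph with $O(m)$ arcs, a source $s$ and a sink $t$, whose paths have length bounded by a constant. Some nodes have an integer capacity, and the other nodes and the arcs are unbounded. All out-neighbors of $s$ have capacity at most $1$, so every flow has value $O(m)$. After splitting the nodes, the following is a special case of the approximation and rounding algorithms of~\cite{Coh}.

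\begin{theorem}[Cohen]\label{th:cohen}
In a network, an integral flow of at least half the maximum value can be computed efficiently.
\end{theorem}

An integral flow is \emph{blocking} if every path from $s$ to $t$ contains a saturated node. Subtracting the flow of Theorem~\ref{th:cohen} from the capacities divides the maximum value by at least two, so $O(\log n)$ repetitions give a blocking flow. We regard it as a family of paths from $s$ to $t$, obtained by matching incoming and outgoing units at each node.

A set $C\subseteq V$ is \emph{balanced} if every component of $G-C$ has at most $2n/3$ vertices. A \emph{$k$-separator} is a family of at most $k$ vertex-disjoint paths whose union is balanced. The following reduction comes from~\cite{AA}, and we include its short proof.

\begin{proposition}\label{prop:reduction}
If a $k$-separator with $k=\log^{O(1)}n$ can be computed efficiently in every connected graph, then so can a DFS tree with a prescribed root $r$.
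\end{proposition}

\begin{proof}
Call a subtree $T$ of $G$ rooted at $r$ \emph{normal} if, whenever two of its vertices are joined by a path with no internal vertex in $T$, one is an ancestor of the other. The DFS trees are the normal spanning trees. If $T$ is normal and $K$ is a component of $G-T$, the neighbors of $K$ lie on one branch of $T$. Let $y_K$ be the deepest of them. Then $T$ remains normal if we add a path which starts at $y_K$ and continues inside $K$. The same holds if we hang from $y_K$ a DFS tree of $K$ rooted at a neighbor of $y_K$.

Start with $T=\{r\}$ and delete $r$ from the separator, which leaves at most $k+1$ paths. While one of them remains, take the component $K$ of $G-T$ containing it. Follow a path from $y_K$ into $K$ until it first meets a remaining path $P$, and continue along the longer side of $P$. Add all this to $T$, and replace $P$ by its unused part, which has at most half as many vertices. After at most $(k+1)\lambda$ steps, $T$ contains the separator. We then recurse in parallel on the components of $G-T$. There are $O(\log n)$ levels of recursion, and the instances of each level are disjoint.
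\end{proof}

\section{Computing a low-degree hierarchy}\label{sec:hierarchy}

A graph need not have a spanning tree of small degree, and the following structure will replace it. A \emph{hierarchy} of a set $W\subseteq V$ consists of a partition of $W$ into possibly empty \emph{levels} $V_1,\dots,V_d$ and of a spanning subgraph $F$ of $G$. Writing $V_{\le j}=V_1\cup\dots\cup V_j$, we require that any two vertices of $V_j$ which are connected in $G[V_{\le j}]$ are also connected in $F$. The connecting path in $F$ may use any vertex of $G$. Hence deleting vertices from the levels gives a hierarchy of the smaller set.

Given a set $B\subseteq V$, a \emph{$j$-block} is a component of $G[V_{\le j}\setminus B]$, and its \emph{core} is its intersection with $V_j$. There are no $0$-blocks. We use two immediate facts.
\begin{itemize}
\item Every core lies in a single component of $F$.
\item A $j$-block with empty core is a $(j-1)$-block. Any other $j$-block consists of its core and of some $(j-1)$-blocks, each having a neighbor in the core.
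\end{itemize}

The point of the next statement is that the levels already built allow us to build the next one.

\begin{proposition}\label{prop:level}
Let $X\subseteq V$ and let $(V_1,\dots,V_d,F)$ be a hierarchy of $V\setminus X$ with $d\le\lambda$. We can efficiently find a set $B\subseteq V$ with $|B|\le|X|/2$, and add to $F$ at most $O(\lambda^6)$ edges at each vertex, so that any two vertices of $X\setminus B$ which are connected in $G-B$ are connected in $F$.
\end{proposition}

\begin{proof}
Let $q=32\lambda^3$ and start with $B=\emptyset$. Both $B$ and $F$ will only grow. A \emph{class} is a nonempty intersection of $X$ with a component of the current $F$. A \emph{$j$-link} is a path of $G-B$ whose ends are in different classes and whose internal vertices are in $V_{\le j}$. In particular, a $0$-link is an edge. Enlarging $B$ or $F$ creates no $j$-link. It suffices to destroy all $d$-links, since a path of $G-B$ between vertices of $X$ can be cut at its vertices in $X$.

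We destroy the $j$-links for $j=0,\dots,d$ in turn. So fix $j$, and if $j\ge1$ assume that there is no $(j-1)$-link. A class is \emph{live} if it contains an end of a $j$-link. We describe a round which divides the number of live classes by at least two.

Number the classes with $\lambda$ bits. For each of the $2\lambda$ choices of a position and a bit, call a class \emph{sending} if it has this bit at this position, and \emph{receiving} otherwise. For each choice we build a network, using the classes, the blocks and the set $B$ from the start of the round. For $j\ge1$ its nodes are the following:
\begin{itemize}
\item the sending classes, with capacity $1$;
\item the vertices of $X\setminus B$, and two copies of each vertex of $V_j\setminus B$, with capacity $q$;
\item the cores of the $j$-blocks, and two copies of each $(j-1)$-block, all unbounded.
\end{itemize}
The arcs express membership and adjacency, so that the paths from $s$ to $t$ are the sequences
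\[
s,\ K,\ x,\ U,\ z,\ Z,\ z',\ U',\ x',\ t.
\]
Here $x$ is in the sending class $K$, the vertex $x'$ is in a receiving class, and $z,z'$ are in the core $Z$. The $(j-1)$-block $U$ is adjacent to $x$ and $z$, and may be skipped if $xz$ is an edge. The same holds for $U'$ with $z'$ and $x'$. First copies are used for $U,z$, and second copies for $z',U'$. For $j=0$, the paths are simply $s,K,x,x',t$ with $xx'\in E$, and the capacities are the same.

Every $j$-link from a sending class to a receiving class gives such a path. Indeed, for $j\ge1$ it is not a $(j-1)$-link, and we take for $z$ and $z'$ its first and last vertices in $V_j$. Conversely, the vertices $x,x'$ of any such path are the ends of a $j$-link.

We compute a blocking flow in each network, and add to $B$ every vertex of $G$ with a saturated copy. We add to $F$ the edges $xz$, $z'x'$ and $xx'$ used by the flow. For each $(j-1)$-block $U$ used by the flow, we select just one of the segments $x,U,z$ or $z',U,x'$ through it, and add to $F$ a corresponding path with internal vertices in $U$. One segment is enough. Indeed, the neighbors of $U$ in $X\setminus B$ are in a single class since there is no $(j-1)$-link, and its neighbors in $V_j\setminus B$ are in a single core. Thus the two classes joined by any flow path are merged, and both were live.

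Now consider a $j$-link which survives the round, and let $K,K'$ be the former classes of its ends. In some network, $K$ was sending and $K'$ was receiving. The corresponding path contains a saturated node. As the link avoids the new set $B$, this node is $K$. So $K$ was merged with another live class, and by symmetry so was $K'$. Hence every live class now contains two formerly live classes, and after $\lambda$ rounds there is no $j$-link.

In total we compute at most $(d+1)\cdot\lambda\cdot2\lambda\le4\lambda^3$ flows. Each has at most $|X|$ paths, and each path has at most four nodes of capacity $q$. Therefore $|B|\le4\lambda^3\cdot4|X|/q=|X|/2$. Each flow adds at most $2q$ edges of $F$ at any vertex, for a total of $O(\lambda^6)$.
\end{proof}

\begin{theorem}\label{th:hierarchy}
A hierarchy of $V$ with at most $\lambda$ levels, in which $F$ has maximum degree $O(\lambda^7)$, can be computed efficiently.
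\end{theorem}

\begin{proof}
Start with $X=V$, with no level, and with no edge in $F$. After applying Proposition~\ref{prop:level}, the levels $V_1\setminus B,\dots,V_d\setminus B,X\setminus B$ form with $F$ a hierarchy of $V\setminus B$. We repeat with $B$ in place of $X$. The size of $X$ is at least halved each time, so $X$ is empty after at most $\lambda$ steps.
\end{proof}

\section{Anchors}\label{sec:anchors}

We are now given sets of vertices $Z_1,\dots,Z_k$, and we want to gather representatives of these sets in a few components of $F$. We first need to pack small sets deterministically. This is done by the method of conditional expectations, in the manner of Luby~\cite{Luby}.

\begin{proposition}\label{prop:packing}
Consider a family of nonempty sets of total size $O(m)$, each of size at most $\rho=\log^{O(1)}n$. An inclusion-wise maximal subfamily of pairwise disjoint sets can be computed efficiently.
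\end{proposition}

\begin{proof}
The \emph{degree} of an element is the number of remaining sets containing it. Let $D$ be a power of two which bounds all degrees, and let $\mathcal E$ be the family of remaining sets with an element of degree more than $D/2$. A \emph{conflict} is a pair of sets of $\mathcal E$ together with a common element. There are at most $\rho D|\mathcal E|/2$ conflicts.

Given a coloring of $\mathcal E$, we can append a bit to the color of each set so that at most half of the monochromatic conflicts remain monochromatic. To do so, start with each set in a group of its own, with bit $0$, and merge the groups in pairs $O(\log n)$ times. When two groups are merged, flip all bits of one of them if this leaves fewer monochromatic conflicts between the two. To decide this, it suffices to count in each group the sets having a given element, color and bit, which is done by sorting. Each conflict is examined in exactly one merge and is unaffected by later flips, which proves the claim.

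Starting from a single color and appending $\lceil\log_2(2\rho D)\rceil$ bits, we obtain at most $4\rho D$ colors and at most $|\mathcal E|/4$ monochromatic conflicts. At least half of the sets are in none of these conflicts, so some color gives at least $|\mathcal E|/(8\rho D)$ pairwise disjoint sets. We output them, and delete all sets meeting them.

Each chosen set contains an element lying in more than $D/2$ sets of $\mathcal E$, and these elements are distinct. Thus at least $|\mathcal E|/(16\rho^2)$ sets of $\mathcal E$ are deleted. Degrees only decrease, so $\mathcal E$ is empty after $O(\rho^2\log n)$ repetitions, and we can halve $D$. Once $D<1$, no set remains.
\end{proof}

\begin{theorem}\label{th:anchors}
Let $(V_1,\dots,V_d,F)$ be a hierarchy of $V$ with $d\le\lambda$. Let $Z_1,\dots,Z_k\subseteq V$ be nonempty sets of total size $O(m)$, and let $1\le M\le q=\log^{O(1)}n$ be integers. We can efficiently find a set $B\subseteq V$ with $|B|\le k/q$, add edges to $F$, and choose for some indices $a$ an \emph{anchor} in $Z_a$, so that:
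\begin{enumerate}
\item[(i)] every component of $G-B$ meets $Z_a$ for fewer than $M$ indices $a$ without anchor;
\item[(ii)] the anchors lie in at most $k/M$ components of $F$;
\item[(iii)] at each vertex, the number of added edges plus the number of indices anchored there is at most $4dq$.
\end{enumerate}
\end{theorem}

\begin{proof}
Call an index \emph{free} as long as it has no anchor. We start with $B=\emptyset$ and perform steps $j=1,\dots,d$, so that after step $j$:
\begin{center}
$(*_j)$\quad every $j$-block meets $Z_a$ for fewer than $M$ free indices $a$.
\end{center}
Note that $(*_0)$ is vacuous and that $(*_d)$ is (i). Only vertices of $V_j$ enter $B$ during step $j$, so the $(j-1)$-blocks do not change during this step.

A \emph{route} for $a$ is a path from $Z_a$ to a vertex of $V_j$, all of whose other vertices lie in one $(j-1)$-block. If $Z_a$ meets a $j$-block with nonempty core, then $a$ has a route to this core. To \emph{use} a route means to add its edges to $F$ and to take its first vertex as the anchor of $a$.

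We first \emph{open} some $j$-blocks, by repeating the following. For each unopened $j$-block which meets $Z_a$ for $p\ge M$ free indices $a$, form $\lfloor p/M\rfloor$ disjoint groups of $M$ such indices, and add the name of the block to each group. Apply Proposition~\ref{prop:packing} to all the groups. For each chosen group, open its block, whose core is nonempty by $(*_{j-1})$, and use a route to this core for each of the $M$ indices. By maximality, a block which stays unopened loses at least $\lfloor p/M\rfloor\ge p/(2M)$ of its free indices. So after $O(M\log n)$ repetitions, every unopened $j$-block meets $Z_a$ for fewer than $M$ free indices.

Next we build a network whose paths are $s,a,U,z,t$. Here $a$ is a free index with capacity $1$, and $z$ is a vertex in the core of an open block, with capacity $q$. The node $U$ is an unbounded $(j-1)$-block meeting $Z_a$ and adjacent to $z$, and may be skipped if $z\in Z_a$. We compute a blocking flow, use a route for each flow path, and add the saturated vertices $z$ to $B$.

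To check $(*_j)$, let $K$ be a $j$-block for the new set $B$. If $K$ lies in an unopened block, we are done. If its core is empty, we apply $(*_{j-1})$. Otherwise, a free index $a$ with $Z_a$ meeting $K$ would have a route to an unsaturated core vertex of an open block. This is impossible since the flow is blocking.

Every index is anchored at most once. Each vertex of $B$ accounts for $q$ indices, so $|B|\le k/q$. Each open block accounts for $M$ indices, and every anchor is connected in $F$ to the core of an open block, which gives (ii). During step $j$, a vertex of $V_j$ is on at most $M+q$ used routes, and a $(j-1)$-block meets fewer than $M$ of them by $(*_{j-1})$. Hence the routes can be computed efficiently. Each route contributes at most $2$ at any vertex to the count in (iii), so each step contributes at most $4q$.
\end{proof}

Anchors lying in a few components of small degree can be linked in pairs. We do this with left paths, as defined in~\cite{BTV}.

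\begin{proposition}\label{prop:pairing}
Suppose that $p$ tokens are placed on vertices of a subgraph $F$ of $G$, and lie in $c$ components of $F$. Suppose also that at each vertex, the degree in $F$ plus the number of tokens is at most $\Delta$. We can efficiently find at least $(p-c)/(4\Delta)$ vertex-disjoint paths of $F$, each joining the positions of two distinct tokens.
\end{proposition}

\begin{proof}
Root a spanning forest of $F$, hang a new leaf for each token, and delete the vertices with no token among their descendants. Call a vertex a \emph{fork} if it has at least two children. There are $p$ leaves and $c$ trees, hence at least $(p-c)/\Delta$ forks.

Order the children of each vertex, and cut all edges except those leading to a leftmost child. This splits the forest into \emph{left paths}, each ending at a token. A left path is \emph{even} or \emph{odd} according to the number of cut edges between it and the root. By symmetry, assume that even paths contain at least half of the forks. Each of these forks has its own odd path, starting at its second child.

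Along each even path, pair the forks consecutively from the top. Each pair gives a path between two tokens, made of the segment between the two forks and of their odd paths. If the lowest fork is left over, we join its odd path to the end of the even path. The resulting paths are disjoint, and their number is at least a quarter of the number of forks. It remains to remove the new leaves from them.
\end{proof}

\section{Merging the paths of a separator}\label{sec:merging}

We begin with the sweep. It yields a partition $(I,C,O)$ like that of~\cite{BTV}, in which $I$ is large and connected, and $C$ becomes balanced when one more vertex is added.

\begin{proposition}\label{prop:sweep}
Given a $k$-separator, we can efficiently find a partition $(I,C,O)$ of $V$ and a vertex $x\in I$ such that:
\begin{itemize}
\item $C$ is spanned by at most $k$ disjoint paths, and no edge joins $I$ to $O$;
\item $G[I]$ is connected and $|I|\ge n/2$;
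\item every component of $G[I]-x$ has at most $2n/3$ vertices.
\end{itemize}
\end{proposition}

\begin{proof}
List the vertices of the separator path after path, each path in its own order, and let $C_i$ be the set left after deleting the first $i$ of them. By binary search, find the least $i$ such that $G-C_i$ has a component $I$ with at least $n/2$ vertices. It exists since $G$ is connected. Let $C=C_i$ and $O=V\setminus(I\cup C)$. If $i=0$, then $|I|\le2n/3$ and any $x\in I$ will do. Otherwise let $x$ be the $i$th vertex of the list. By minimality of $i$, we have $x\in I$, and the components of $G[I]-x$ have fewer than $n/2$ vertices.
\end{proof}

Since $V\setminus I$ has at most $n/2$ vertices, we can move up to $n/6$ vertices out of $I$ without losing balance. This slack is what allows us to shorten the paths.

\begin{theorem}\label{th:merge}
There is a value $\Delta=O(\lambda^7)$ with the following property. From a $k$-separator with $128\Delta\le k\le n$, we can efficiently compute a $k'$-separator with $k'\le k-k/(128\Delta)$.
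\end{theorem}

\begin{proof}
Apply Proposition~\ref{prop:sweep}, and let $P_1,\dots,P_k$ be the paths spanning $C$, some of which may be empty. Set
\[
L=\lceil\log_2(m+1)\rceil,\qquad M=4L,\qquad q=100ML^2 .
\]
Apply Theorem~\ref{th:hierarchy} to $G[I]$, obtaining a hierarchy whose graph $F$ is a subgraph of $G[I]$. Choose $\Delta=O(\lambda^7)$ to be at least the degree bound of that theorem plus $4\lambda qL$.

\medskip\noindent\emph{Choosing a prefix of each path.}
List the $\ell_a$ edges between $P_a$ and $I$ in the order of their ends along $P_a$. Let $Z_a(i)$ be the set of ends in $I$ of the first $i$ of them. We run a binary search for all indices $a$ simultaneously, starting from $t_a=0$ and $u_a=\ell_a+1$. In a round, every index with $u_a-t_a\ge2$ takes part with the set $Z_a(i_a)$, where $i_a=\lfloor(t_a+u_a)/2\rfloor$. We apply Theorem~\ref{th:anchors} in $G[I]$ to these sets. If $a$ receives an anchor, we set $u_a=i_a$, and this anchor replaces any earlier one. Otherwise we set $t_a=i_a$. After $L$ rounds we have $u_a=t_a+1$ for every $a$.

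Write $Z_a=Z_a(t_a)$, and let $B$ be the union of the sets returned in the $L$ rounds, so that $|B|\le Lk/q$. Call $a$ \emph{loose} if $t_a=\ell_a$. Every other index has an anchor in $Z_a(t_a+1)$. By (ii), these anchors lie in at most $Lk/M=k/4$ components of $F$. By (iii), at each vertex the degree in $F$ plus the number of anchors is at most $\Delta$.

A \emph{pocket} of $a$ is a component of $G[I]-B$ which meets $Z_a$. A \emph{gate} of $a$ is a vertex of $B$ which is in $Z_a$ or is adjacent to a pocket of $a$. If $t_a>0$, then $a$ took part in some round with the set $Z_a$ and received no anchor in that round. So by (i), each component of $G[I]-B$ is a pocket of at most $ML$ indices. It follows that the set $A_0$ of indices whose pockets have total size at most $8MLn/k$ satisfies $|A_0|\ge7k/8$.

\medskip\noindent\emph{Discarding the gates which cannot be used.}
Starting from $A_0$ and $B_0=B$, we construct sets $A_i$ and $B_i$ such that $B_i$ contains all gates of all indices of $A_i$. Consider the network whose paths are $s,a,U,h,t$, where $a\in A_i$ has capacity $1$, the pocket $U$ of $a$ has capacity $1$, and the vertex $h\in B_i$ is adjacent to $U$ and has capacity $2$. A pocket shared by several indices is a single node, and $U$ may be skipped if $h\in Z_a$. Compute a blocking flow, and let $B_{i+1}$ be the set of saturated vertices of $B_i$.

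If $|B_{i+1}|\ge\frac34|B_i|$, we stop. Otherwise, we obtain $A_{i+1}$ by removing from $A_i$ every index which carries flow or has a pocket carrying flow. As the flow is blocking, all gates of the remaining indices are in $B_{i+1}$. The flow has at most $2|B_i|$ paths, so at most $2ML|B_i|$ indices are removed.

The process stops after $O(\log n)$ iterations, having removed at most $8ML|B|\le k/8$ indices in total. Let $A^*=A_i$ and $B^*=B_i$ at that point, and let $b=|B^*|$. Then $|A^*|\ge3k/4$, and the last flow saturates at least $3b/4$ vertices of $B^*$.

\medskip\noindent\emph{Trimming paths.}
Let $z\in Z_a$, or let $z$ be the anchor of $a$. To \emph{trim $P_a$ at $z$}, take the first edge $vz$ with end $z$ in the list of $P_a$, and delete the vertices of $P_a$ before $v$. The path now starts at a neighbor of $z$. If $a$ is loose, we may also trim $P_a$ by deleting it entirely. In all cases, every neighbor in $I$ of a deleted vertex belongs to $Z_a$.

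Suppose that we trim at most $2Lk/q$ paths, all with indices in $A^*$. We claim that every set $C'$ which contains $B^*\cup\{x\}$ and all undeleted vertices of $C$ is balanced. Let $W$ be the union of the pockets of the trimmed indices. By the definition of $A_0$,
\[
|W|\le\frac{2Lk}{q}\cdot\frac{8MLn}{k}<\frac n6 .
\]
Let $I'=I\setminus(W\cup C')$, and consider an edge $uv$ with $u\in I'$ and $v\notin C'$. If $v\notin I$, then $v$ was deleted from some path $P_a$, so $u\in Z_a\subseteq W\cup B^*$, a contradiction. If $v\in W$, then $u$ is in the same pocket or is a gate of a trimmed index, again a contradiction. Hence $v\in I'$. Every component of $G-C'$ is therefore contained in $I'\subseteq I\setminus\{x\}$ or in $(V\setminus I)\cup W$. In both cases it has at most $2n/3$ vertices, which proves the claim.

\medskip\noindent\emph{Merging paths.}
Let $g=\lceil k/(16\Delta)\rceil$. Both $b$ and $g$ are at most $Lk/q$, the latter because $g\le k/(8\Delta)$ and $\Delta\ge q$. In each of the cases below we trim at most $2\max(b,g)$ paths. We then add, as one-vertex paths, the vertices of $B^*\cup\{x\}$ which are not yet covered. By the claim, the result is a separator.
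\begin{itemize}
\item Suppose that $b\ge g/2$. Each vertex $h$ saturated by the last flow is reached from two distinct indices $a,a'\in A^*$. This gives a path of $G[I]$ from $Z_a$ to $Z_{a'}$ through $h$, whose other vertices lie in the pockets used by the two flow paths. Since pockets and indices have capacity $1$, these paths are disjoint and involve distinct indices. For each of them, we trim $P_a$ and $P_{a'}$ at its ends and concatenate the three paths. We are left with at most $k-\frac34b+\frac14b+1\le k-g/4+1$ paths.

\item Suppose that $b<g/2$ and that $A^*$ has at least $k/4$ loose indices. We delete the paths of $g$ of them, and are left with at most $k-g+b+1\le k-g/2+1$ paths.

\item Otherwise $b<g/2$, and at least $k/2$ indices of $A^*$ have an anchor. These anchors lie in at most $k/4$ components of $F$. Placing a token at each of them, we obtain from Proposition~\ref{prop:pairing} a family of $g$ disjoint paths of $G[I]$, each joining the anchors of two indices $a,a'$. We trim $P_a$ and $P_{a'}$ at their anchors and concatenate as above. Again at most $k-g+b+1\le k-g/2+1$ paths are left.
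\end{itemize}
In every case $k'\le k-k/(64\Delta)+1\le k-k/(128\Delta)$. The whole construction makes $O(\log n)$ calls to efficient procedures, so it is efficient.
\end{proof}

\begin{theorem}\label{th:main}
Given a connected undirected graph with $n$ vertices and $m$ edges, and a vertex $r$, a DFS tree rooted at $r$ can be computed deterministically with work $m\log^{O(1)}n$ and depth $\log^{O(1)}n$.
\end{theorem}

\begin{proof}
The one-vertex paths form an $n$-separator. After $O(\Delta\log n)$ applications of Theorem~\ref{th:merge}, we have a separator with fewer than $128\Delta$ paths. We conclude by Proposition~\ref{prop:reduction}.
\end{proof}

\begin{corollary}
Within the same bounds we can find a path from $r$ which cannot be extended at its other end, and a path from $r$ whose removal leaves components with at most $n/2$ vertices.
\end{corollary}

\begin{proof}
In a DFS tree rooted at $r$, take respectively the path to any leaf, and the path to the deepest vertex whose subtree has more than $n/2$ vertices.
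\end{proof}

\section{Questions}

Our method is limited to undirected graphs, since Proposition~\ref{prop:pairing} traverses a tree in both directions. In a digraph, DFS is at least as hard as single-source reachability, which suggests the following target.

\begin{problem}
Can a DFS tree of a digraph, or a circuit separator as in~\cite{BTV,Kao}, be computed within polylogarithmic factors of the work and depth of reachability?
\end{problem}

In the undirected case, the number of logarithmic factors could certainly be lowered. Can polylogarithmic depth be achieved with work $O(m)$?

Finally, our algorithm is built from connected components, packings of small sets and flows along paths of bounded length. Can it be adapted to compute a DFS tree in a stream, with $\tilde O(n)$ memory and polylogarithmically many passes?

\end{document}
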